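# Dynamic Games with Asymmetric Information: Folk Theorems with Signaling and Sequential Decomposition of Equilibrium Payoffs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study discounted dynamic games in which each agent privately observes his own Markov state and all actions are public. No communication is assumed, so information travels only by signaling. Under a full-dimensionality condition, we determine the limit of the set of all perfect Bayesian equilibrium payoffs as the agents become patient, in two settings. In the first, utilities depend on all the states, the dynamics are exogenous and stationary, and a generic controllability condition holds. We prove that the limit exists. It is described by immunity to undetectable deviations and two payoff levels for each agent. These are obtained from dynamic programs on a time-invariant state space, which always have solutions. In the second setting, values are private, the dynamics may be controlled, and no genericity is needed. The limit is then given explicitly by decentralized team problems and minmax values. In a multiple access game, it is the whole throughput region of cooperating agents.

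## I. Introduction

### Background and Motivation

Firms with private costs and transmitters with private queues interact over long periods while their circumstances change. When such agents cooperate, the common information approach [2] reduces their problem to dynamic programming. A fictitious coordinator tracks the public belief and tells each agent how to act on his private state.

Ouyang, Tavafoghi and Teneketzis [1] carried this approach over to strategic agents (see also [3]). Their common information based perfect Bayesian equilibria (CIB-PBE) are found by backward induction, with a fixed point problem at every belief. They conjectured that such equilibria always exist, but this is false [4], [5]. Moreover, strategies that depend on the past only through beliefs leave out many of the rewards and punishments that sustain cooperation. Two questions remain. What can strategic agents achieve over all equilibria? Can the answer be found by dynamic programming?

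For patient agents, these questions are well understood when private states are independent over time [6], [7] or when the state is public [8]. For persistent private states, the closest results are the following.

- Escobar and Toikka [9] attain efficient payoffs above a stationary minmax value, with private values and communication.
- Hörner, Takahashi and Vieille [10] also assume communication, and allow imperfect monitoring. They prove a folk theorem for independent private values. For interdependent values they characterize a subset of the equilibrium payoffs, attained by truthful reporting.
- Renault, Solan and Vieille [11] find the limit set of sender-receiver games for a special class of chains. They show that their description fails for other chains.
- Escobar and Llanes [12] construct nearly optimal equilibria without communication when one agent is informed.

To our knowledge, the full limit set was unknown for general interdependent values. It was also unknown, even for private values, when several agents with persistent states cannot communicate. The existence of a limit is itself an issue, since it can fail in stochastic games [13].

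### Signaling

Folk theorems are proved by switching among modes of play that reward and punish different agents. With persistent states, each switch occurs at a belief produced by earlier signals. The new mode is also worth different amounts in different states, which changes the earlier incentives to signal. Waiting for the states to mix makes these effects small, but a small error can destroy an equilibrium that rests on indifference.

With interdependent values we cancel the errors exactly. Between two modes, the agents play a short sequence of publicly drawn actions. Under a rank condition, its distribution can deliver any small payoff that depends on an agent's own state.

With private values, an agent cares only about the distribution of the others' actions. We enforce that distribution and let each agent choose how his actions depend on his state.

Several tools are borrowed. Promised values come from [14], and the geometric argument from [6], [7]. Blocks of random length are used in [10]. Transfers are balanced as in [15], [16]. Bounding the payoffs of an auxiliary game without solving it follows [9], [17], and simulated states appear in [11]. Lemma 3 is a dynamic form of the duality between transfers and undetectable deviations [19].

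### Contribution

The contributions are: (1) the convergence and characterization of all equilibrium payoffs with interdependent values, with or without communication (Theorem 1 and Corollary 1); (2) a sequential decomposition for these payoffs that always has a solution (Lemma 4); and (3) an explicit folk theorem without communication for private values and controlled dynamics (Theorem 2).

### Organization

Sections II and III give the model and the solution concept. Section IV treats interdependent values, and Section V private values. Section VI presents an example and Section VII concludes. Proofs are in Appendices A–C.

### Notation

Superscripts index agents, and $-n$ denotes all agents but $n$. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the supremum norm, $\mathbb B(v,r)$ for a closed Euclidean ball, and $e_n$ for a coordinate vector. The *span* of a function is its maximum minus its minimum. Sets converge in the Hausdorff distance.

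## II. System Model

There are $N\ge2$ agents. Agent $n$ has a finite state space $\mathcal X^n$ and a finite action set $\mathcal A^n$. Let $\mathcal X$ and $\mathcal A$ be the product sets. The initial states are independent, with laws $\pi_1^n$.

Each period $t=1,2,\dots$ begins with a public lottery. It has finitely many outcomes, and its law, which may depend on the public history, is part of the strategy profile. Agent $n$ observes his state $X_t^n$, and the agents simultaneously choose publicly observed actions $A_t^n$. The states then move independently, according to transition matrices $P^n_{A_t}$. Agent $n$'s payoff is

$$(1-\delta)\,\mathbb E\sum_{t\ge1}\delta^{t-1}\phi^n(X_t,A_t),\qquad \|\phi^n\|\le1. \tag{1}$$

Utilities are not observed. This is the discounted, time-homogeneous version of the model of [1], with public lotteries and without its public state and noisy public observations.

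Throughout, any two rows of each $P_a^n$ are within total variation distance $\rho$, where $\rho\in(0,1)$. Thus $P^n_a$ multiplies spans by at most $\rho$. Put $B=2/(1-\rho)$.

An *interim vector* is an element $z=(z^n)_n$ of $\mathcal Z=\prod_n\mathbb R^{\mathcal X^n}$. We identify $\mathbb R^N$ with the *constant* vectors, whose components do not depend on the state. For a product belief $\pi$, write $\pi z=(\pi^nz^n)_n\in\mathbb R^N$. For $g:\mathcal X\to\mathbb R^N$, define $I_\pi g\in\mathcal Z$ by

$$(I_\pi g)^n(x^n)=\sum_{x^{-n}}\pi^{-n}(x^{-n})g^n(x).$$

Section IV uses the first two assumptions below. Section V uses only the third.

**Assumption 1 (Exogenous Stationary Dynamics).** Each $P_a^n=P^n$ is independent of $a$, has positive entries and is invertible. The prior $\pi_1$ is the stationary law $\mu$ of $P=\bigotimes_nP^n$.

**Assumption 2 (Controllability).** Let $\tilde\phi(x,a)=\phi(x,a)-\bar\phi(x)$, where $\bar\phi(x)$ is the average of $\phi(x,a)$ over $a\in\mathcal A$. For every product belief $\pi$, the vectors $I_\pi P^k\tilde\phi(\cdot,a)$, for $0\le k<|\mathcal X|$ and $a\in\mathcal A$, together with the constant vectors, span $\mathcal Z$.

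**Assumption 3 (Private Values).** Each $\phi^n$ depends only on $(x^n,a)$.

## III. Solution Concept

### A. Perfect Bayesian Equilibrium

A *node* $h$ is a public history at which actions are about to be chosen. Strategies may depend on an agent's whole history.

**Definition 1 (PBE).** A belief system assigns to each node a product distribution on the agents' state trajectories. Each agent uses its factors as his belief about the others. The factor of agent $n$ starts at $\pi_1^n$ and is updated by Bayes' rule on his action. After an action of probability zero, it may be any law on the trajectories that are possible given the past actions, and it does not depend on the others' simultaneous actions. It is then extended by $P_a^n$. A *perfect Bayesian equilibrium* (PBE) is a strategy profile with such beliefs, in which every agent's strategy is optimal after each of his histories. The set of PBE payoffs is denoted by $E_\delta$.

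**Definition 2 (Scheme).** A *scheme* specifies the lotteries and, at each node $h$, a product belief $\pi_h$ on $\mathcal X$, prescriptions $\sigma_h^n(a^n|x^n)$, and posteriors $\nu_h^n(\cdot|a^n)$. Its *public behavior* is

$$q_h^n(a^n)=\sum_{x^n}\pi_h^n(x^n)\sigma_h^n(a^n|x^n).$$

The posterior follows Bayes' rule if $q_h^n(a^n)>0$. Otherwise it is any law on the states that are possible given the past actions. After the action profile $a$, the belief is $\pi^n_{h,a}=\nu_h^n(\cdot|a^n)P_a^n$.

For a quantity attached to nodes, the subscript $(h,a)$ denotes its average over the lottery that follows $a$ at $h$. The subscript $0$ denotes its average over the initial lottery. The *support* $\mathcal A_h^n$ is the set of actions that $\sigma_h^n$ uses in some state. We write

$$\langle g\rangle_h(x^n,a^n)=\sum_{x^{-n},a^{-n}}\pi_h^{-n}(x^{-n})\,\sigma_h^{-n}(a^{-n}|x^{-n})\,g(x,a).$$

Given a discount factor $\beta$, transfers $\tau_h:\mathcal A\to\mathbb R^N$ and values $z_h\in\mathcal Z$, the *incentive condition* is that, for all $h,n,x^n,a^n$,

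$$z_h^n(x^n)\ \ge\ \big\langle\phi^n+\tau_h^n+\beta P_a^nz^n_{h,a}\big\rangle_h(x^n,a^n),\quad\text{with equality if }\sigma_h^n(a^n|x^n)>0. \tag{2}$$

**Lemma 1 (Recursive Form).** A vector $v$ belongs to $E_\delta$ if and only if some scheme satisfies (2) with $\beta=\delta$, $\tau=0$, bounded values $z$, and $v=(1-\delta)\pi_1z_0$.

*Proof.* See Appendix A.

### B. Discussion

Definition 1 is the usual notion for games with observed actions and independent types [18]. Its beliefs have the product form of those in a CIB-PBE. A CIB-PBE also requires prescriptions to depend on the history only through time and beliefs. We impose no such restriction.

## IV. Limit Equilibrium Payoffs and Sequential Decomposition

### A. Preliminaries

In this section Assumption 1 holds. We give a coordinator the power to tax actions.

**Definition 3 (Plan).** A *$\beta$-plan* is a scheme with bounded taxes $y_h^n:\mathcal A^n\to\mathbb R$ and bounded vectors $b_h\in\mathcal Z$, such that $\pi_hb_h=0$ and

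$$b_h^n(x^n)+y_h^n(a^n)\ \ge\ \big\langle\phi^n+\beta P^nb^n_{h,a}\big\rangle_h(x^n,a^n),\quad\text{with equality if }\sigma_h^n(a^n|x^n)>0. \tag{3}$$

Its payoff is (1) with $\delta=\beta$, taxes excluded. Let $F_\beta$ be the closure of the set of payoffs of plans that start at $\mu$.

The initial lottery makes $F_\beta$ convex. By Lemma 2 below, an agent's expected tax equals his expected utility, so taxes are a public measure of utility. The most and the least of this measure that agent $n$ can produce are the bounded solutions of

$$\begin{aligned}
\ell_h^{n,\max}&=\max_{a^n\in\mathcal A^n}\Big[y_h^n(a^n)+\beta\sum_{a^{-n}}q_h^{-n}(a^{-n})\,\ell^{n,\max}_{h,a}\Big],\\
\ell_h^{n,\min}&=\min_{a^n\in\mathcal A_h^n}\Big[y_h^n(a^n)+\beta\sum_{a^{-n}}q_h^{-n}(a^{-n})\,\ell^{n,\min}_{h,a}\Big].
\end{aligned}$$

Optimizing over plans that start at $\mu$, put

$$\underline m^n_\beta=(1-\beta)\inf\ell_0^{n,\max},\qquad \overline m^n_\beta=(1-\beta)\sup\ell_0^{n,\min},$$

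$$D_\beta=\{v\in F_\beta:\ \underline m^n_\beta\le v^n\le\overline m^n_\beta\ \text{ for all }n\}. \tag{4}$$

The lower level plays the role of the minmax value. The upper level appears because an agent at his best equilibrium cannot be promised any further reward.

**Lemma 2.** (a) In every plan, $q_h^n\cdot y_h^n$ is agent $n$'s expected current utility at $h$, and $\|b_h\|\le B$. Restricting taxes to $\|y_h^n\|\le Y:=1+2B$ changes none of $F_\beta$, $\underline m^n_\beta$, $\overline m^n_\beta$.

(b) $E_\beta\subseteq D_\beta$.

*Proof.* See Appendix A.

The set $F_\beta$ has a description that does not mention taxes. Call a deviation *undetectable* if it leaves the law of the public history unchanged.

**Lemma 3.** $F_\beta$ is the closure of the set of payoffs of those strategy profiles of the $\beta$-discounted game in which no agent gains from an undetectable deviation.

*Proof.* See Appendix A.

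### B. Sequential Decomposition

The coordinator's state is $s=(\pi,b)$, where $\pi b=0$ and $\|b\|\le B$. A *move* at $s$ is a finite lottery over tuples $(b',\sigma,\nu,y,(b_a)_{a\in\mathcal A})$. The mean of $b'$ must be $b$. Each tuple must have $\pi b'=0$, $\|y\|\le Y$ and posteriors as in Definition 2. It must also satisfy (3) with $b_h=b'$ and $b_{h,a}=b_a$. Its successor states are $s_a=(\pi_a,b_a)$.

Let $\mathcal S_\beta$ be the largest set of states each of which has a move with all successors in the set. We use only such moves.

**Lemma 4 (Sequential Decomposition).** For every $\pi$ there is a $b$ with $(\pi,b)\in\mathcal S_\beta$. Each of the following equations, where $\lambda\in\mathbb R^N$, has a unique bounded solution on $\mathcal S_\beta$:

$$\begin{aligned}
J_\lambda(s)&=\sup_{\text{moves}}\mathbb E\Big[\sum_n\lambda_n\,q^n\cdot y^n+\beta\sum_aq(a)J_\lambda(s_a)\Big],\\
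\underline J^n(s)&=\inf_{\text{moves}}\mathbb E\max_{a^n}\Big[y^n(a^n)+\beta\sum_{a^{-n}}q^{-n}(a^{-n})\underline J^n(s_a)\Big],\\
\overline J^n(s)&=\sup_{\text{moves}}\mathbb E\min_{a^n\text{ in the support}}\Big[y^n(a^n)+\beta\sum_{a^{-n}}q^{-n}(a^{-n})\overline J^n(s_a)\Big].
\end{aligned}$$

The support function of $F_\beta$ is $(1-\beta)\sup_bJ_\lambda(\mu,b)$. Moreover, $\underline m^n_\beta=(1-\beta)\inf_b\underline J^n(\mu,b)$ and $\overline m^n_\beta=(1-\beta)\sup_b\overline J^n(\mu,b)$.

*Proof.* See Appendix A.

### C. The Folk Theorem

The next theorem says that the coordinator's power to tax is worth nothing in the limit.

**Theorem 1.** Let Assumptions 1 and 2 hold.

(a) There are constants $C$ and $\beta_0<1$ with the following property. If $\beta\in(\beta_0,1)$, $r\ge C(1-\beta)\log\frac1{1-\beta}$ and $\mathbb B(v,2r)\subseteq D_\beta$, then $\mathbb B(v,r)\subseteq E_\delta$ for all $\delta$ close enough to $1$.

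(b) Suppose that, along some sequence $\beta\to1$, the sets $D_\beta$ contain balls of a fixed positive radius. Then there is a compact convex set $D$ such that

$$\lim_{\delta\to1}E_\delta=\lim_{\delta\to1}D_\delta=D.$$

*Proof.* See Appendix B.

The hypothesis of (b) is the full-dimensionality condition. By Lemma 2(b), it is necessary for $E_\delta$ to have a limit with nonempty interior. Both hypotheses of the theorem have simple sufficient conditions.

**Lemma 5.** (a) Suppose that $P$ has distinct nonzero eigenvalues, which is true of generic transition matrices. Assumption 2 holds if, for each $n$ and each left eigenvector $\psi$ of $P^n$ with eigenvalue other than $1$, the number $\sum_x\psi(x^n)\mu^{-n}(x^{-n})\phi^n(x,a)$ is not constant in $a$. If $|\mathcal A|\ge2$, this excludes only finitely many proper subspaces of utilities.

(b) The hypothesis of Theorem 1(b) holds if some interior point $v$ of $\operatorname{conv}\{\mu\phi(\cdot,a):a\in\mathcal A\}$ satisfies, for all $n$,

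$$v^n>\min_{a^{-n}}\sum_{x^n}\mu^n(x^n)\max_{a^n}\sum_{x^{-n}}\mu^{-n}(x^{-n})\phi^n(x,a).$$

*Proof.* See Appendix A.

The theorem also covers messages sent before actions, as in [9]–[11]. Let each period consist of a fixed number of rounds, each with a lottery and simultaneous public actions. The state is fixed during the period, and $\phi$ depends on the list $a$ of all the period's actions. Apply (2), (3) and the definitions of $\ell^{n,\max}$ and $\ell^{n,\min}$ round by round. In every round but the last, replace $\phi$ by $0$, $\beta$ by $1$, and $P^n$ by the identity.

**Corollary 1.** Theorem 1 holds with several rounds per period, where $\mathcal A$ in Assumption 2 is the set of action lists.

*Proof.* See Appendix B.

## V. Private Values and Controlled Dynamics

We now impose only Assumption 3. Transitions may depend on actions, and the prior is arbitrary.

For $\lambda\in\mathbb R^N$, let $H_L(\lambda)$ be the maximum of $\mathbb E\sum_{t\le L}\sum_n\lambda_n\phi^n$ over the strategy profiles in which agents with $\lambda_n\le0$ use only public information. This is a team problem with control sharing, of the kind solved by the common information dynamic program [2], [20].

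An *$L$-period punishment* of agent $n$ consists of public lotteries and strategies of the others that use only public information. Let $V_L^n$ be the infimum, over punishments, of his best total utility. Problems of this kind are studied in [21].

**Theorem 2.** Let Assumption 3 hold. The limits $H(\lambda)=\lim_LH_L(\lambda)/L$ and $\underline v^n=\lim_LV_L^n/L$ exist and do not depend on the prior. Suppose that

$$D^*=\{v:\ \lambda\cdot v\le H(\lambda)\text{ for all }\lambda,\quad v^n\ge\underline v^n\text{ for all }n\}$$

has nonempty interior. Then both $E_\delta$ and the set of Bayesian Nash equilibrium payoffs converge to $D^*$. Each interior point of $D^*$ belongs to $E_\delta$ for all $\delta$ close enough to $1$.

*Proof.* See Appendix C.

**Corollary 2.** Under the hypotheses of Theorem 2, fix strictly positive weights $\lambda$. Let $v$ be a limit point, as $L\to\infty$, of the per-period payoffs of team-optimal strategies. If $v^n\ge\underline v^n$ for all $n$, then $v$ is a limit of PBE payoffs.

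*Proof.* See Appendix C.

Thus patient strategic agents can match optimal decentralized control, including the gains from signaling.

## VI. Example: Multiple Access Broadcast Game

We consider a private-values variant of the game in [1]. Each of two agents has a buffer $X^n_t\in\{0,1\}$ and decides whether to transmit, $A_t^n\in\{0,1\}$. An agent with an empty buffer may send a dummy packet. Agent $n$ delivers $G_t^n=X_t^nA_t^n(1-A_t^{-n})$ packets. A new packet then arrives with probability $p\in(0,1)$, and it is dropped if the buffer is still full. With a dropping cost $c\in[0,1/p]$, his utility is

$$\phi^n=G_t^n-cp\,(X_t^n-G_t^n).$$

Every transition leads to a full buffer with probability at least $p$, so we can take $\rho=1-p$.

Every arrival is delivered or dropped, apart from at most one stored packet. Hence a long-run throughput $\theta^n$ gives the payoff $(1+c)\theta^n-cp$, and we can apply Theorem 2 to throughputs.

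The minmax throughput is $0$, because the other agent can always transmit. If $\lambda_1>0\ge\lambda_2$, the team value is $\lambda_1p$, attained when only agent 1 transmits. The opposite case is symmetric. If both weights are nonpositive, the value is $0$. All these constraints follow from $0\le\theta^n\le p$. The equilibrium throughputs therefore converge to

$$\{\theta\ge0:\ \lambda\cdot\theta\le T(\lambda)\text{ for all }\lambda\ge0\},$$

where $T(\lambda)$ is the best weighted throughput of cooperating agents with the same information. This region contains $(0,0)$, $(p,0)$ and $(0,p)$, so its interior is nonempty. In the limit, strategic behavior costs no throughput.

## VII. Conclusion

We characterized all limit equilibrium payoffs for two classes of dynamic games with signaling. In both, dynamic programs for a coordinator describe the whole limit set, whether or not belief-based equilibria exist. Theorem 1 gives this set as a limit of dynamic programming values, not in closed form. It does not cover controlled dynamics or nonstationary priors. Neither theorem covers noisy public observations of the states.

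## Appendix A

*Proof of Lemma 1.* Fix strategies and beliefs as in Definition 1. Let $\pi_h^k$ be the belief about agent $k$'s current state. Let $\sigma_h^k$ be the conditional law of his action given that state.

The probability of a history factors over agents. So, from any history and whatever agent $n$ does, the others' current states and actions have conditional law $\pi_h^{-n}\sigma_h^{-n}$ at each node $h$ that he reaches. He therefore faces a discounted Markov decision problem with state $(h,x^n)$. Its Bellman equation has a unique bounded solution $z^n$. His strategy is sequentially rational if and only if it uses only maximizing actions. This is (2) with $\tau=0$.

A PBE thus gives the required scheme, if we prescribe a maximizing action in states of probability zero. Conversely, a scheme defines strategies. Extend its beliefs to trajectories by Bayes' rule. After an action of probability zero, draw the current state from $\nu$, and the earlier states from their conditional law under open-loop play. This gives a PBE. ∎

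We use two ways of producing plans.

*Centering.* Suppose that (2) holds with bounded values and bounded transfers of the form $\tau_h^n(a^n)$. Then (3) holds with

$$c_h=\pi_hz_h,\qquad b_h=z_h-c_h,\qquad y_h^n(a^n)=c_h^n-\tau_h^n(a^n)-\beta\sum_{a^{-n}}q_h^{-n}(a^{-n})c^n_{h,a}. \tag{5}$$

If $\tau^n=0$, then $c^n$ solves both equations preceding (4), so $\ell^{n,\max}=\ell^{n,\min}=c^n$.

*Constant plans.* From any belief, prescribe a fixed profile $a$ forever and let posteriors equal priors. Fine every other action by a large constant. Centering gives a plan.

*Proof of Lemma 2.* Average (3) under $\pi_h^n\sigma_h^n$. The terms in $b$ vanish by Bayes' rule, which proves the first claim.

By (3), $b_h^n$ is a maximum over $a^n$ of functions whose span is at most $2+\rho\sup_{h'}\operatorname{span}b^n_{h'}$. Hence its span is at most $B$. Since it has mean zero, $\|b_h\|\le B$.

The right side of (3) is thus at most $1+B$ in absolute value. So $y\ge-Y$ everywhere and $y\le Y$ on the supports. Replacing $y$ by $\min(y,Y)$ preserves (3), the payoff and $\ell^{n,\min}$, and does not raise $\ell^{n,\max}$. This proves (a).

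For (b), center the scheme given by Lemma 1. The resulting plan has payoff $v$, and $(1-\beta)\ell_0^{n,\max}=(1-\beta)\ell_0^{n,\min}=v^n$. ∎

*Proof of Lemma 3.* In a plan, agent $n$ maximizes utility minus taxes. An undetectable deviation leaves his expected taxes unchanged, so it cannot raise his utility.

Conversely, take a profile with no profitable undetectable deviation. On the nodes of positive probability it induces $\pi,\sigma,q$ as in Lemma 1. Fix $n$, and let $u$ be his total discounted utility.

Consider his strategies that stay in the supports. Describe each by the probabilities $\xi$ of the triples $(h,x^n,a^n)$. These form a compact convex set in the product topology. For taxes with $\|y\|\le1/(1-\beta)$, define

$$\mathcal L(\xi,y)=\mathbb E^\xi\sum_t\beta^{t-1}\big[\phi^n-y_h(A_t^n)+q_h^n\cdot y_h\big],$$

where $h$ is the node at time $t$. If $q^\xi$ is the public behavior of $\xi$, then

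$$\min_y\mathcal L(\xi,y)=\mathbb E^\xi\sum_t\beta^{t-1}\phi^n-\frac1{1-\beta}\,\mathbb E^\xi\sum_t\beta^{t-1}\|q_h^\xi-q_h^n\|_1. \tag{6}$$

Modify $\xi$ as follows. Accept its proposed action $a^n$ with probability $\min\{1,q_h^n(a^n)/q_h^\xi(a^n)\}$. At the first rejection, draw an action from the normalized positive part of $q_h^n-q_h^\xi$. From then on, play $q^n$ regardless of the state.

Acceptance depends only on the node and the proposed action, so the modified strategy has public behavior $q^n$. It is therefore undetectable. The first rejection occurs at $t$ with probability at most $\frac12\mathbb E^\xi\|q_h^\xi-q_h^n\|_1$, and it costs at most $2\beta^{t-1}/(1-\beta)$. Hence (6) is at most $u$.

A continuous function on a product of compact convex sets that is affine in each variable has a saddle point [22]. So some $y$ satisfies $\max_\xi\mathcal L(\xi,y)\le u=\mathcal L(\sigma^n,y)$. Every state has positive probability at each node under consideration. Hence (2) holds on the supports, with transfers $q_h^n\cdot y_h-y_h(a^n)$.

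Do this for every agent. After an action outside a support, continue with a constant plan, and deter that action by a large fine. Centering gives a plan with the original payoff. ∎

*Proof of Lemma 4.* A union of sets with the defining property of $\mathcal S_\beta$ has that property, so $\mathcal S_\beta$ is well defined. Constant plans give the first claim. By Lemma 2, plans with $\|y\|\le Y$ are exactly the history-dependent choices of moves in $\mathcal S_\beta$.

Each right side is a monotone $\beta$-contraction on bounded functions, so it has a unique fixed point. Iterating the equation shows that no plan does better than this fixed point. Choosing a move within $\zeta$ of the optimum at every state gives a plan within $\zeta/(1-\beta)$ of it. ∎

*Proof of Lemma 5.* (a) Let $\chi$ be the right eigenvector of $P^n$ that corresponds to $\psi$, with $\psi\chi=1$. Its eigenvalue is simple for $P$. The associated spectral projection is therefore a complex polynomial in $P$ of degree less than $|\mathcal X|$.

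This projection maps $\tilde\phi^k(\cdot,a)$ to $c_a^k\chi(x^n)$ for each agent $k$. By hypothesis, $c_a^n\ne0$ for some $a$. After applying $I_\pi$, component $n$ is $c_a^n\chi$, and every other component is constant. These eigenvectors and the constants span $\mathbb C^{\mathcal X^n}$. Taking real and imaginary parts gives Assumption 2.

Distinct nonzero eigenvalues are generic because the determinant and the discriminant of $P$ are nonzero polynomials in the transition probabilities. To see this, take triangular stochastic matrices whose diagonal entries, other than one entry $1$ in each matrix, are multiplicatively independent.

(b) Constant plans show that $F_\beta$ contains the convex hull and that $\overline m^n_\beta\ge\max_a\mu\phi^n(\cdot,a)$. Now let the others play $a^{-n}$ forever, enforced by fines. Let agent $n$ play a myopic best response, without transfers. By (5), $\underline m^n_\beta$ is at most the displayed minmax. So $D_\beta$ contains a fixed ball around $v$. ∎

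## Appendix B

Both theorems use the following lemma.

**Lemma 6.** Let $W=\mathbb B(v,r)$ and $c,M>0$. The following holds for all small enough $s>0$. Suppose that $w\in W$, $|Z|\le M$ and $|\xi|\le Ms^2$. If either $|w-v|\le r/2$ or $(w-v)\cdot Z\le-c|w-v|$, then $w+sZ+\xi\in W$.

*Proof.* The case $|w-v|\le r/2$ is immediate. Otherwise,

$$|w+sZ+\xi-v|^2\le|w-v|^2-scr+O(s^2).\qquad∎$$

Given a unit vector $\lambda$ and transfers $\gamma^n(a^n)$, define the *balanced* transfers

$$\tau^n(a)=\gamma^n(a^n)-\lambda_n\sum_{k\ne n}\frac{\lambda_k\gamma^k(a^k)}{1-\lambda_k^2}. \tag{7}$$

We use (7) with $|\lambda_k|=1$ only when $\gamma^k=0$, and then omit that term. Since $\sum_{n\ne k}\lambda_n^2=1-\lambda_k^2$, we have $\lambda\cdot\tau=0$. If each $\gamma^k$ has mean zero under $q^k$, the average of $\tau^n$ over the others' actions is $\gamma^n$.

*Proof of Theorem 1(a).* Put $\varepsilon=1-\beta$ and $\eta=1-\delta$. Constants in $O(\cdot)$ depend only on the game, unless stated otherwise.

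**Step 1: A scheme for each direction.** We claim that, for every unit vector $\lambda$, some scheme starting at $\mu$ satisfies (2) with

$$\|\tau\|,\|z\|=O(\varepsilon^{-5}),\qquad \lambda\cdot\tau_h(a)\le O(\varepsilon),\qquad \varepsilon\,\lambda\cdot\mu z_0\ge\lambda\cdot v+2r-O(\varepsilon). \tag{8}$$

Take a plan with $\|y\|\le Y$ and any vectors $\ell_h\in\mathbb R^N$ of size $O(1/\varepsilon)$. By (3), the values $z_h=b_h+\ell_h$ satisfy (2) with the transfers

$$\gamma_h^n(a^n)=\ell_h^n-y_h^n(a^n)-\beta\sum_{a^{-n}}q_h^{-n}(a^{-n})\ell^n_{h,a}=O(1/\varepsilon).$$

Suppose first that $|\lambda_n|\le1-\varepsilon^4$ for all $n$. Choose a plan with payoff within $\varepsilon$ of $v+2r\lambda$. Let $\ell_h$ be the expected discounted utility from $h$. By Lemma 2(a), $\gamma_h^n$ has mean zero under $q_h^n$. Balancing by (7) gives (8).

Otherwise $\lambda$ is within $\sqrt2\,\varepsilon^2$ of some $\pm e_n$. In this case take $\ell^k=0$ and $\tau^k=\gamma^k$ for $k\ne n$.

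- For $-e_n$, choose a plan with $\varepsilon\ell_0^{n,\max}\le v^n-2r+\varepsilon$. Take $\ell^n=\ell^{n,\max}$ and $\tau^n=\gamma^n$. Then $\tau^n\ge0$.
- For $e_n$, choose a plan with $\varepsilon\ell_0^{n,\min}\ge v^n+2r-\varepsilon$, and take $\ell^n=\ell^{n,\min}$. Then $\gamma^n\le0$ on the supports, so $\tau^n=\min(\gamma^n,0)$ still satisfies (2).

This gives (8) for $\pm e_n$ with transfers of size $O(1/\varepsilon)$. Hence (8) also holds for $\lambda$.

**Step 2: Normalization.** Let $G=\sum_k\beta^kP^k\bar\phi$. The average of $\pi^{-n}_{h,a}$ over $a^{-n}$ is $\pi_h^{-n}P^{-n}$. Hence replacing $\phi$ by $\tilde\phi$ and $z_h$ by $z_h-I_{\pi_h}G$ preserves (2). At every discount factor, this shifts payoffs by $-\mu\bar\phi$. Shifting $v$ by the same vector preserves (8). So we may assume that $\sum_a\phi(x,a)=0$ and $\|\phi\|\le2$.

Put $k_0=|\mathcal X|$. There is a $\kappa>0$ with the following property. For every $\pi$, every $\delta\in[\frac12,1]$ and every $f\in\mathcal Z$ with $\|f\|\le2\kappa$, there are distributions $\alpha_k$ on $\mathcal A$ and a constant vector $g=O(1)$ such that

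$$I_\pi\sum_{k<k_0}\delta^kP^k\sum_a\alpha_k(a)\phi(\cdot,a)=f+g. \tag{9}$$

Indeed, by Assumption 2 the left side, as a linear map of real coefficients $\alpha$, is onto $\mathcal Z$ modulo constants. By compactness, it has right inverses bounded uniformly in $(\pi,\delta)$. Adding a multiple of the uniform distribution to $\alpha_k$ does not change the left side. Small coefficients can therefore be turned into distributions.

**Step 3: Episodes.** Choose an integer $K\ge k_0$, with $K=O(\log(1/\varepsilon))$, for which $\varepsilon^{-6}\rho^K$ is below a small constant determined by the game. Let $\delta$ be close enough to $1$ that $\delta-\beta\ge\varepsilon/2$ and $\delta^K\ge4/5$.

Play consists of episodes. An episode starts with a product belief $\pi$, a promise $w\in W=\mathbb B(v,r)$, and a correction $f\in\mathcal Z$ with $\|f\|\le\kappa$. It is designed to have the interim value

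$$f+w/\eta. \tag{10}$$

Let $\lambda=(w-v)/|w-v|$, with $\lambda$ arbitrary if $w=v$. Take the scheme of Step 1 for $\lambda$. The episode has two phases.

*Calibration phase.* For $K$ periods, numbered $k=0,\dots,K-1$, an action profile is drawn publicly from $\alpha_k$. Each agent plays his component, whatever his state. Posteriors equal priors, also after deviations. For $k\ge k_0$, $\alpha_k$ is uniform.

Define $\omega\in\mathcal Z$ by $\omega^n=(P^n)^Kz_0^n-\mu^nz_0^n$. Then $\|\omega\|=O(\varepsilon^{-5}\rho^K)\le\kappa$. Choose $\alpha_0,\dots,\alpha_{k_0-1}$ and $g$ by (9), with $f-\delta^K\omega$ in place of $f$.

Let $d^n\le K$ count agent $n$'s deviations in this phase. At its end, set

$$c=\delta^{-K}(w/\eta-g)-\mu z_0-5d\in\mathbb R^N. \tag{11}$$

*Signaling phase.* The agents follow the lotteries and prescriptions of the chosen scheme. At its node $h$, the actual belief $\tilde\pi_h$ may differ from $\pi_h$. It starts at $\pi P^K$ and is updated by Bayes' rule. After an action of probability zero, we use the scheme's posterior.

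Initially, for each $n$ there is a number $t>0$ such that

$$t\pi_h^n\le\tilde\pi_h^n\le(1+O(\rho^K))\,t\pi_h^n.$$

Multiplying both beliefs by the same likelihood, normalizing them, and applying $P^n$ all preserve this property, with the same factor $1+O(\rho^K)$. Giving both the same posterior preserves it too. Hence $\|\tilde\pi_h-\pi_h\|_1=O(\rho^K)$ at every node, however late.

Write $\langle\cdot\rangle^\sim_h$ for the average under $\tilde\pi_h$, and define the error

$$\Delta_h^n=\big\langle\phi^n+\tau_h^n+\beta P^nz^n_{h,a}\big\rangle_h^\sim-\big\langle\phi^n+\tau_h^n+\beta P^nz^n_{h,a}\big\rangle_h=O(\varepsilon^{-5}\rho^K).$$

After the profile $a$ is played at $h$, the phase continues with probability $\beta/\delta$. Otherwise a new episode starts, at the current belief, with

$$w'=\frac{\eta}{\delta-\beta}\big(\varepsilon c+\tau_h(a)\big),\qquad f'^n=-\frac1{\delta-\beta}(P^n)^{-1}\Delta_h^n(\cdot,a^n). \tag{12}$$

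The choice of $K$ gives $\|f'\|=O(\varepsilon^{-6}\rho^K)\le\kappa$.

**Step 4: Promises stay in $W$.** Substitute (11) into (12) and use $\delta-\beta=\varepsilon-\eta$. This gives

$$w'=w+\frac\eta\varepsilon Z+O_\beta(\eta^2),\qquad Z=w-\varepsilon\mu z_0+\tau_h(a)+\varepsilon(Kw-g-5d).$$

For fixed $\beta$, both $Z$ and the constant in $O_\beta$ are bounded uniformly over all histories. Since $\lambda\cdot w\le\lambda\cdot v+r$, (8) yields

$$\lambda\cdot Z\le-r+O(\varepsilon K)\le-r/2,$$

provided that $C$ is large. By Lemma 6, $w'\in W$ for all $\delta$ close enough to $1$. The construction is therefore well defined after every history.

**Step 5: Incentives.** Assign the value $z_h+c$ to node $h$ of the signaling phase, and the value (10) to the start of each episode. Assign values within the calibration phase by backward recursion along the prescribed actions. By (9) and (11), this recursion gives, at the start of the episode,

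$$(f-\delta^K\omega+g)+\delta^K(\omega+\mu z_0)+(w/\eta-g-\delta^K\mu z_0)=f+w/\eta.$$

So the assignments agree.

In the calibration phase, a deviation gains at most $4$ in current utility. It does not affect the states or the beliefs, and it loses at least $5\delta^K\ge4$ through $c$.

In the signaling phase, by (12), the value of action $a^n$ in state $x^n$ is

$$\begin{aligned}
&\big\langle\phi^n+\beta P^nz^n_{h,a}+\beta c^n+(\delta-\beta)(P^nf'^n+w'^n/\eta)\big\rangle_h^\sim\\
&\qquad=\big\langle\phi^n+\tau_h^n+\beta P^nz^n_{h,a}\big\rangle_h^\sim-\Delta_h^n+c^n\\
&\qquad=\big\langle\phi^n+\tau_h^n+\beta P^nz^n_{h,a}\big\rangle_h+c^n.
\end{aligned}$$

By (2) for the chosen scheme, this is at most $z_h^n(x^n)+c^n$, with equality for the prescribed actions.

Thus (2) holds exactly at every node, with discount factor $\delta$, no transfers and bounded values. Start with $\pi=\mu$, $f=0$ and any $w\in W$. Lemma 1 gives $w\in E_\delta$. ∎

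*Proof of Theorem 1(b).* By (a) and Lemma 2(b), there is a ball $\mathbb B(v_0,r_0)\subseteq E_\delta\subseteq D_\delta$ for all $\delta$ near $1$. Let $D$ be the set of limits of sequences $v_j\in D_{\beta_j}$ with $\beta_j\to1$.

Take such a limit $v$ and any $s\in(0,1)$. By convexity, $D_{\beta_j}$ contains $\mathbb B((1-s)v+sv_0,\,sr_0/2)$ for large $j$. By (a), $(1-s)v+sv_0\in E_\delta$ for all $\delta$ near $1$. Letting $s\to0$ shows that

$$D\subseteq\liminf E_\delta\subseteq\limsup D_\delta=D.$$

All the sets lie in $[-1,1]^N$, so both families converge to $D$. As a limit of convex sets, $D$ is convex. ∎

*Proof of Corollary 1.* Lemmas 1 and 2 and Steps 1 and 2 apply round by round. Spans do not grow in the additional rounds, and the bounds on $\ell$ are multiplied by the number of rounds.

In the calibration phase, draw a whole action list for each period. Let $d^n$ count deviations in all rounds. Each deviation still gains at most $4$.

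In the signaling phase, define $\Delta_h^n$ in every round, and allow a new episode only after the last round of a period. In (12), replace $\tau_h(a)$ and $\Delta_h^n(\cdot,a^n)$ by their sums over the period's rounds. Assign to node $h$ the value $z_h+c$, plus the sum of $\tau-\Delta$ over the earlier rounds of the period.

For agent $n$, this sum depends only on past actions and on $x^n$, which is fixed during the period. It therefore appears on both sides of (2), and the identity of Step 5 holds in every round. Step 4 and part (b) are unchanged, apart from constants. ∎

## Appendix C

Under Assumption 3, agent $n$'s expected utility depends on the others' strategies only through the lotteries and their public behavior $q^{-n}$. His own public behavior is determined by his strategy and his prior. Both facts follow because the probability of a history factors over agents. We allow strategies with private randomization, which are equivalent to behavioral strategies by Kuhn's theorem.

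**Lemma 7 (Simulation).** Given a strategy of agent $n$ for one prior, he has a strategy for any other prior with the same public behavior. Against every $q^{-n}$ and over every horizon, the two total expected utilities differ by at most $B$.

*Proof.* He draws a fictitious state from the first prior and applies the given strategy to it. He updates it by $P^n_{A_t}$, maximally coupled with the transition of his true state. The fictitious state and the actions then have their original law. The two states differ at time $t$ with probability at most $\rho^{t-1}$, and $\sum_t2\rho^{t-1}=B$. ∎

*Proof of Theorem 2.* Concatenating strategies and using Lemma 7 gives

$$H_{L+L'}\ge H_L+H_{L'}-B\|\lambda\|_1,\qquad V^n_{L+L'}\le V_L^n+V_{L'}^n+B.$$

So the limits exist, and by Lemma 7 they do not depend on the prior. On each of the finitely many sign patterns of $\lambda$, the functions $H_L/L$ have a common Lipschitz constant. Their convergence is therefore uniform on the unit sphere.

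**Step 1: The upper bound.** Take a Bayesian Nash equilibrium with payoff $v$. In each block of $L$ periods, agent $n$ can respond to the others' public behavior. By Lemma 7, he obtains at least $V_L^n-B$ in the block. Hence

$$v^n\ge(V_L^n-B)/L-O(L(1-\delta)).$$

Now fix $\lambda$. Let each agent with $\lambda_n\le0$ apply his strategy to an independent simulated copy of his state process. This changes no public behavior. So agents with $\lambda_n>0$ keep their payoffs. Each of the others gets the payoff of a unilateral deviation, which is at most $v^n$. Thus the weighted payoff does not fall.

Conditional on the random seeds, the new profile is admissible in the team problem. Summation by parts gives

$$\lambda\cdot v\le(1-\delta)^2\sum_L\delta^{L-1}H_L(\lambda),$$

and the right side tends to $H(\lambda)$. So every limit point of Bayesian Nash equilibrium payoffs lies in $D^*$.

It remains to show that, if $\mathbb B(v,3r)\subseteq D^*$, then $v\in E_\delta$ for $\delta$ near $1$. Put $W=\mathbb B(v,r)$ and $C_0=\sqrt N(3B+3)$. Fix $L$ so large that, for all unit vectors $\lambda$ and all $n$,

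$$H_L(\lambda)\ge L(\lambda\cdot v+2r)+C_0,\qquad V_L^n\le L(v^n-2r)-C_0. \tag{13}$$

**Step 2: A block for each direction.** We choose target public behavior $\hat q$ for $L$ periods.

- If $\lambda=-e_n$, take a punishment, with its lotteries, that holds agent $n$ to $V_L^n+1$.
- Otherwise take a pure team-optimal profile for $H_L(\lambda)$. Let $T^n$ be agent $n$'s total utility under it. Let $\hat q$ be its public behavior, extended arbitrarily where undefined. For agents with $\lambda_n\le0$, $\hat q^n$ is their pure public strategy.

Agent $n$ is *free* if $\lambda=\pm e_n$, and *tested* otherwise. Fix $\Lambda$ so large that

$$2L^2N\sqrt{|\mathcal A|(2L+2B+1)/\Lambda}\le1. \tag{14}$$

Suppose the block is played from some belief, with completely mixed prescriptions $\sigma$ and public behavior $q$. For a tested agent, define the score

$$p_h^n(a^n)=-\Lambda\big[(q_h^n-\hat q_h^n)(a^n)-\hat q_h^n\cdot(q_h^n-\hat q_h^n)\big].$$

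Its mean is $0$ under $\hat q_h^n$, and $-\Lambda|q_h^n-\hat q_h^n|^2$ under $q_h^n$. A free agent has score $0$. Let $\Pi^n$ be the total score over the block, and put

$$\gamma_h^n(a^n)=\mathbb E^\sigma[\Pi^n\mid h,a^n]-\mathbb E^\sigma[\Pi^n\mid h].$$

Balance these transfers by (7), and let $\Gamma\in\mathbb R^N$ be their sum over the block. Then $\lambda\cdot\Gamma=0$ and $\mathbb E^\sigma\Gamma=0$.

Suppose that agent $n$ uses any strategy from node $h$, with the transfers held fixed. The terms $\gamma^k$ with $k\ne n$ have conditional mean zero. The expected sum of his own future terms telescopes to $\mathbb E[\Pi^n]-\mathbb E^\sigma[\Pi^n\mid h]$. So $\Gamma^n$ and $\Pi^n$ give him the same incentives.

Let $R=\mathbb E^\sigma\sum_{t=0}^{L-1}\delta^t\phi$ be the expected utility vector of the block. Given a promise $w\in W$, define

$$w'=\delta^{-L}\big[w+(1-\delta)(\Gamma-R)\big]=w+(1-\delta)Z+O((1-\delta)^2), \tag{15}$$

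where $Z=Lw+\Gamma-R$. Both $|Z|$ and the constant in (15) are at most some $M_\lambda$ that does not depend on $\sigma$, the belief, or $\delta$ near $1$.

Cover the unit sphere by finitely many open balls, with centers $\lambda_j$ on the sphere and radii $Lr/(2M_{\lambda_j})$. Using a partition of unity, choose continuous probabilities $\alpha_j(w)$ on $W$ with the following property. If $|w-v|>r/2$ and $\alpha_j(w)>0$, then $(w-v)/|w-v|$ lies in the $j$-th ball.

Fix $\delta$ such that $L^2(1-\delta)\le1$ and Lemma 6 applies with $s=1-\delta$, $c=Lr/2$ and $M=\max_jM_{\lambda_j}$. Discounting then changes any agent's block utility by at most $1$.

**Step 3: A fixed point.** Consider the tree in which each block starts with a lottery over $j$ and then uses direction $\lambda_j$. For small $\zeta>0$, let $\Sigma_\zeta$ be the set of prescriptions on this tree that give every action probability at least $\zeta$. It is compact and convex in the product topology.

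Each $\sigma\in\Sigma_\zeta$ determines beliefs by Bayes' rule. It also determines a promise $w_s$ at each block start $s$. The first promise is $v$, and the next is the projection of (15) onto $W$. The lottery at $s$ has probabilities $\alpha_j(w_s)$.

Let $U_s^n(x^n)$ be agent $n$'s optimal total discounted utility at $s$, before the lottery. Here he faces these lotteries and $q^{-n}$, and must give each action probability at least $\zeta$. Put $b_s=U_s-\pi_sU_s$. The span recursion in the proof of Lemma 2 gives $\|b_s\|\le B$. At each node, all these objects are continuous in $\sigma$; for $U$ this follows from discounting.

Agent $n$'s *block problem* is to maximize, under the same constraint,

$$\mathbb E\Big[\sum_{t=0}^{L-1}\delta^t\phi^n+\Pi^n+\delta^Lb^n_{s'}(X^n)\Big], \tag{16}$$

where $s'$ is the next block start and $X^n$ is his state there. The scores, $b$ and $q^{-n}$ are held fixed. This is a finite Markov decision problem, and its action values are continuous in $\sigma$.

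Map $\sigma$ to the set of prescriptions in $\Sigma_\zeta$ that maximize these action values at every node and state. This correspondence has a closed graph and nonempty convex values. On a compact convex subset of a locally convex space, such a correspondence has a fixed point [23]. Let $\sigma$ be one. For $\zeta$ small enough, $\sigma^n$ is within $1$ of the unconstrained optimum of (16), from every node and state.

**Step 4: Payoffs in a block.** Let $n$ be tested, and fix a node $h$. By playing $\hat q^n$ regardless of his state, he gets expected future score zero. Under $\sigma$, averaged over $\pi_h^n$, his expected future score is at most $-\Lambda|q_h^n-\hat q_h^n|^2$. Near-optimality in (16) gives

$$\Lambda|q_h^n-\hat q_h^n|^2\le2L+2B+1\quad\text{at every node }h.$$

Couple two plays until their first different action. By (14), replacing the behavior of tested opponents by their targets changes an agent's block utility by at most $1$. The same bound holds if we also replace his own strategy by his target, when he is tested and that target is pure.

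Suppose first that the block uses a team profile. If $\lambda_n>0$, agent $n$ can simulate his team strategy by Lemma 7. This gives him expected score zero and discounted block utility at least $T^n-B-2$. His expected score under $\sigma$ is nonpositive. Comparing the two in (16) gives

$$R^n\ge T^n-3B-3.$$

If $\lambda_n<0$, he is tested and his target is pure. The coupling and Lemma 7 then give $R^n\le T^n+B+2$. Hence $\lambda\cdot R\ge H_L(\lambda)-C_0$.

If the block uses a punishment of agent $n$, the coupling and Lemma 7 give $R^n\le V_L^n+B+3$.

In both cases, (13) yields $\lambda\cdot R\ge L(\lambda\cdot v+2r)$, so $\lambda\cdot Z\le-Lr$. If $\alpha_j(w)>0$ and $|w-v|>r/2$, it follows that $(w-v)\cdot Z\le-(Lr/2)|w-v|$. By Lemma 6, $w'\in W$. Thus the projection is inactive after every lottery outcome of positive probability. From now on, consider only histories in which all lottery outcomes have positive probability.

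**Step 5: Promises are kept.** Put $d_s=\pi_sU_s-w_s/(1-\delta)$, which is bounded. By (15), the true discounted continuation value after a block is

$$\delta^LU_{s'}=\delta^Lb_{s'}+\frac{w_s}{1-\delta}+\Gamma-R+\delta^Ld_{s'}.$$

Without the last term, Step 2 shows that agent $n$'s true problem in the block is equivalent to (16). Its solution is $\sigma^n$. Since $\mathbb E^\sigma\Gamma=0$ and $\pi_{s'}b_{s'}=0$, its value averaged over $\pi_s^n$ is $w_s^n/(1-\delta)$.

Therefore $\|d_s\|\le\delta^L\sup_{s'}\|d_{s'}\|$, and so $d=0$. Hence $\sigma$ is optimal in the true game at every node and state, subject to the constraint $\zeta$. Its payoff is $v$.

**Step 6: Removing the constraint.** Let $\zeta\to0$. The tree is countable, so along a subsequence the prescriptions, beliefs, posteriors, lottery probabilities and values converge at every node.

Keep the lottery outcomes whose limit probabilities are positive. The limit is a scheme. The constrained Bellman equations converge to (2), with $\beta=\delta$ and $\tau=0$, and the payoff is still $v$. Lemma 1 gives $v\in E_\delta$.

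The set $D^*$ is compact and is the closure of its interior. Together with Step 1, this proves the convergence of both payoff sets. ∎

*Proof of Corollary 2.* At a team optimum with positive weights, no agent gains by applying his strategy to an independent simulated state. Such a gain would leave the others' payoffs unchanged and raise the team objective.

The argument of Step 1 therefore bounds the $\lambda'$-weighted total payoff by $H_L(\lambda')$, for every $\lambda'$. Hence $v\in D^*$, and Theorem 2 applies. ∎
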